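\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage[T1]{fontenc}
\newcommand\bbox{\hfill\rule{4pt}{8pt}\bigbreak}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }

\title{No polynomial bound for chromatic number.\\ Excluding a tree of radius two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The polynomial Gy\'arf\'as-Sumner conjecture says that for every forest $H$, the graphs with no induced copy of $H$ have chromatic
number bounded by a polynomial in their clique number. We show that this is false, already for the nine-vertex tree $H$ obtained
from $K_{1,4}$ by subdividing each edge once. For all large $w$, there is a graph with no induced copy of $H$, with clique number
at most $w$, and with chromatic number at least $w^{(\log w)^{1/7}}$. More generally, the conjecture fails for every forest that has
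a component which is not very nearly a caterpillar.
\end{abstract}

\section{Introduction}
We write $\chi(G)$, $\omega(G)$ and $\alpha(G)$ for the chromatic number, clique number and stability number of a graph $G$, and
call $G$ {\em $H$-free} if it has no induced copy of $H$. A class of graphs closed under induced subgraphs is {\em $\chi$-bounded}
if the chromatic number of its members is at most some function of their clique number (see~\cite{survey} for background).
Because there are graphs of large girth and large chromatic number~\cite{erdos}, excluding one graph $H$ can produce a
$\chi$-bounded class only when $H$ is a forest. Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} proposed that every forest does so:

\begin{thm}\label{GSconj}
{\bf Conjecture: } If $H$ is a forest, then the class of $H$-free graphs is $\chi$-bounded.
\end{thm}

This is still open. Among the known cases are the trees of radius two, by a theorem of Kierstead and Penrice~\cite{kierstead},
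and the subdivisions of stars, by a theorem of Scott~\cite{scott}.

The bounds in those theorems are very large, and much recent work asks whether they need to be. Call a forest $H$ {\em good} if
there is a polynomial $f$ with $\chi(G)\le f(\omega(G))$ for all $H$-free graphs $G$. Esperet~\cite{esperet} asked whether every
$\chi$-bounded class has a polynomial bound. Bria\'nski, Davies and Walczak~\cite{bdw} showed that the answer is no, but their classes
do not exclude a forest. That left open the following, known as the polynomial Gy\'arf\'as-Sumner conjecture:

\begin{thm}\label{polyconj}
{\bf Conjecture: } Every forest is good.
\end{thm}

Scott, Seymour and Spirkl proved that forests of stars~\cite{poly2} and double stars~\cite{poly3} are good, and Nguyen~\cite{p5}
proved that the five-vertex path is good. For the six-vertex path, Huang, Zhou and Zhou~\cite{p6} obtained a quasi-polynomial bound.
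There is supporting evidence of other kinds too. For every forest $H$, the $H$-free graphs with no $K_{t,t}$ subgraph have chromatic
number polynomial in $t$~\cite{poly1}. For trees of radius two this remains true when $K_{t,t}$ is replaced by the complete
$d$-partite graph with parts of size $t$, for fixed $d$~\cite{poly5}. And \ref{polyconj} holds within graphs of bounded
boxicity~\cite{boxicity}. In the other direction, graphs $G$ with $\alpha(G)<\alpha(H)$ give lower bounds via Ramsey
numbers~\cite{gyarfasprob}, but these are only polynomial. As far as we know, no superpolynomial lower bound has been published
for any forest.

In this paper we disprove \ref{polyconj}. The {\em spider} $S(n_1,\ldots,n_t)$ is the tree formed by $t$ paths, its {\em legs}, with
$n_1,\ldots,n_t$ edges, that share one end and are otherwise disjoint. Thus $S(2,2,2,2)$ has nine vertices and radius two.
We will prove:

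\begin{thm}\label{mainthm}
For all sufficiently large $w$, there is an $S(2,2,2,2)$-free graph $G$ with $\omega(G)\le w$ and
$$\chi(G)\ge w^{(\log w)^{1/7}}.$$
\end{thm}

So neither the theorem of Kierstead and Penrice nor that of Scott has a polynomial version. It also follows that a class defined by
a single excluded induced subgraph can be $\chi$-bounded without having a polynomial bound.

The same graphs rule out most other forests. For a tree $T$, let $T^-$ be obtained by deleting all leaves of $T$. Then $T$ is a
{\em caterpillar} if $T^-$ is a path (possibly null). Let us say $T$ is a {\em near-caterpillar} if either $T$ is a caterpillar, or
$T^-$ can be obtained from a path by attaching one new leaf to its second or third vertex.

\begin{thm}\label{forests}
Every component of a good forest is a near-caterpillar. In particular, none of $S(2,2,2,2)$, $S(2,4,4)$ and $S(3,3,3)$ is good.
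\end{thm}

We do not know whether all caterpillars are good, or whether $S(2,2,2)$ is; and our graphs say nothing against \ref{GSconj} itself.

One reason for the interest in \ref{polyconj}, emphasized in~\cite{poly3}, is that a good forest $H$ satisfies the Erd\H{o}s-Hajnal
conjecture~\cite{eh}: every $n$-vertex $H$-free graph has a clique or stable set of size at least $n^c$, where $c>0$ depends only on $H$.
This weaker property was recently proved for all paths, by Nguyen~\cite{paths1} and by Huang, Zhou and Zhou~\cite{paths2}, while
Hajebi~\cite{hajebi} disproved the version of the Erd\H{o}s-Hajnal conjecture for edge-colourings with three or more colours.
Our graphs have large chromatic number because their stable sets are small, and so for our trees even the weaker property fails:

\begin{thm}\label{EH}
For infinitely many $n$ there is an $n$-vertex graph in which every induced tree is a near-caterpillar, and every clique and
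stable set has size at most $2^{(\log n)^{7/8}}$.
\end{thm}

Graphs are finite and simple, $|G|$ is the number of vertices of $G$, and $[n]$ denotes $\{1,\ldots,n\}$. Logarithms are to base two.
Apart from the inequalities of Markov and Chernoff, the proofs are self-contained.

\section{Stratified graphs}

Our graphs will be built at random, and a random construction tends to contain every small graph. So we need a structural reason
for a tree to be absent, one that is weak enough to leave room for randomness. The reason will be that every stable set of size three
has a distinguished member, its ``apex'', and the apex is preserved when one of the three vertices moves along an edge. In a tree
with enough branching, three vertices can be permuted by such moves, and then no consistent choice of apex is possible.
(These moves are known as token sliding~\cite{hearn}. The argument is an analogue for triples of the forcing relation that
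Gallai~\cite{gallai} used for transitive orientations.)

The vertices of our graphs will be strings. If $x$ is a string, $x_j$ denotes its $j$th term. For strings $x,y$ of the same length,
$\delta(x,y)$ is the least $j$ with $x_j\ne y_j$, and $\delta(x,x)=\infty$.

\begin{thm}\label{strings}
Let $u,v,x,y$ be strings of the same length.
\begin{itemize}
\item $\delta(x,y)\ge \min(\delta(x,v),\delta(v,y))$, with equality if $\delta(x,v)\ne \delta(v,y)$.
\item If the strings are binary, and $\delta(u,y)\le \delta(v,y)=\delta(v,x)$, then $\delta(u,x)=\delta(u,y)$.
\end{itemize}
\end{thm}
\Proof
The first statement is immediate from the definition. For the second, let $j=\delta(v,y)$. If $j=\infty$ then $x=y$ and we are done.
Otherwise $x,y$ both agree with $v$ before position $j$, and both differ from $v$ in position $j$. Since the strings are binary,
$\delta(x,y)>j\ge \delta(u,y)$, and the claim follows from the first statement. This proves \ref{strings}.~\bbox

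A {\em stable triple} is a stable set of size three. A graph is {\em stratified}, with {\em depth} $L$, if its vertices are
strings of length $L$ over some alphabet, and
\begin{itemize}
\item[(S1)] there is no stable triple $\{x,y,z\}$ with $\delta(x,y)=\delta(y,z)=\delta(x,z)$; and
\item[(S2)] if $\{u,v,y\}$ and $\{x,v,y\}$ are stable triples with $\delta(u,y)\le \delta(v,y)<\delta(x,y)$, then $u,x$ are nonadjacent.
\end{itemize}

\begin{thm}\label{stable}
If $G$ is stratified with depth $L$, then $\alpha(G)\le 2^L$.
\end{thm}
\Proof
Let $X$ be stable, and let $p$ be a string of length less than $L$. By (S1), there are at most two letters $s$ such that some
member of $X$ begins with $ps$. Hence $|X|\le 2^L$. This proves \ref{stable}.~\bbox

By \ref{strings} and (S1), the smallest of the three values of $\delta$ on a stable triple occurs exactly twice. So the triple can
be written as $\{v,x,y\}$ with $\delta(v,x)=\delta(v,y)<\delta(x,y)$, for a unique choice of $v$, and we call $v$ its {\em apex}.
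Note that $v$ is the apex of $\{v,x,y\}$ if and only if $\delta(v,y)<\delta(x,y)$.

Let $\{u,v,y\}$ be a stable triple, and suppose there is a path from $u$ to $x$, none of whose vertices is equal or adjacent to
$v$ or to $y$. We say that the stable triple $\{x,v,y\}$ is obtained by {\em sliding $u$ to $x$}.

\begin{thm}\label{slide}
In a stratified graph, let $\{x,v,y\}$ be obtained from a stable triple $\{u,v,y\}$ by sliding $u$ to $x$. Then either the two
triples have the same apex, which is $v$ or $y$, or $u$ is the apex of $\{u,v,y\}$ and $x$ is the apex of $\{x,v,y\}$.
\end{thm}
\Proof
By induction on the length of the path, we may assume that $u,x$ are adjacent. If $v$ is the apex of $\{x,v,y\}$ and not of
$\{u,v,y\}$, then $\delta(u,y)\le \delta(v,y)<\delta(x,y)$, contrary to (S2). Exchanging $u$ and $x$, we see that $v$ is the apex of
both triples or of neither. The same holds for $y$. This proves \ref{slide}.~\bbox

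\begin{thm}\label{trees}
Every induced tree of a stratified graph is a near-caterpillar.
\end{thm}
\Proof
Let $T$ be an induced tree of a stratified graph. All slides below are along paths of $T$, and we apply \ref{slide} to each of them.

\bigskip
\noindent(1) {\em $T^-$ has at most three leaves.}

\bigskip
\noindent Suppose that $p_1,\ldots,p_4$ are distinct leaves of $T^-$. Each $p_i$ has a neighbour $y_i$ that is a leaf of $T$.
The path of $T$ between $y_i$ and $y_j$ contains neither $y_h$ nor $p_h$, for $h\ne i,j$. So in any three of $y_1,\ldots,y_4$,
we can slide any one to the fourth. We may assume that $y_1$ is the apex of $\{y_1,y_2,y_3\}$. Sliding $y_3$ to $y_4$ shows that
$y_1$ is the apex of $\{y_1,y_2,y_4\}$. If instead we slide $y_1$ to $y_4$ and then $y_3$ to $y_1$, we find that $y_4$ is the apex of
$\{y_1,y_2,y_4\}$, a contradiction. This proves (1).

\bigskip
\noindent(2) {\em $T$ does not contain $S(2,4,4)$.}

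\bigskip
\noindent Suppose it does. Let $x$ be the leaf of the short leg, let $y,z$ be the leaves of the other two legs, and let $y'$ be the
middle vertex of the leg containing $y$. Starting from $\{x,y,z\}$, slide $x$ to $y'$, then $z$ to $x$, and then $y'$ to $z$.
We return to the same triple with $x,z$ exchanged, and so neither of $x,z$ is its apex. By the symmetry between the long legs,
neither of $x,y$ is its apex, a contradiction. This proves (2).

\bigskip
\noindent(3) {\em $T$ does not contain $S(3,3,3)$.}

\bigskip
\noindent Suppose it does. For $i=1,2,3$, let $y_i$ be the leaf of the $i$th leg, and let $u_i$ be the vertex of that leg adjacent
to the centre. We may assume that $y_3$ is the apex of $\{y_1,y_2,y_3\}$. For $i=1,2$, sliding $y_3$ to $u_i$ shows that $u_i$ is the
apex of $\{u_i,y_1,y_2\}$; thus $\delta(u_i,y_1)=\delta(u_i,y_2)$, and we call this number $d_i$. In $\{u_1,y_1,y_2\}$ we can
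slide $y_2$ to $u_2$, and so $u_1$ is the apex of $\{u_1,y_1,u_2\}$. Hence
$$d_1=\delta(u_1,y_1)<\delta(u_2,y_1)=d_2.$$
By symmetry $d_2<d_1$, a contradiction. This proves (3).

\bigskip
If $T^-$ is not a path, then by (1) it is a spider $S(n_1,n_2,n_3)$ with $1\le n_1\le n_2\le n_3$, and $T$ contains
$S(n_1+1,n_2+1,n_3+1)$. By (3), $n_1=1$, and by (2), $n_2\le 2$. This proves \ref{trees}.~\bbox

\section{A triangle-free graph}

It remains to find stratified graphs with many vertices, small depth and no large clique. Here is the plan.
The vertices will be all strings in $[m]^L$, and whether $x,y$ are adjacent will depend on what happens in position
$j=\delta(x,y)$, an idea familiar from lexicographic products and from the stepping-up method~\cite{ehr}.
A first attempt is to fix a triangle-free graph on $[m]$, and make $x,y$ nonadjacent when $x_jy_j$ is one of its edges.
The result is stratified. But a triangle-free graph on $[m]$ has a stable set of size $\lfloor m^{1/2}\rfloor$, and so there is a
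clique of size about $m^{L/2}$, which is far too large.

To do better, we give each vertex $x$ a random ``key'' $h_j(x)$ for each position $j$, and use a triangle-free graph $\Gamma$
whose vertices are pairs consisting of a letter and a key. Of course $\Gamma$ has large stable sets too, but in each of them, only a
few letters will appear with many keys. On the other hand, a large set of vertices has many keys in nearly every position. So in nearly
every position a large clique has only a few letters to choose from, and this will bound its size.

The keys destroy (S2). To restore it we must impose a further condition on nonadjacent pairs, and this has to be cheap enough not to
create large cliques. We arrange that $\Gamma$ reads a key only through $r$ binary strings computed from it, where $r$ is
very small compared with $m$. The further condition then prescribes only the positions where these strings first differ.

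We begin by fixing some numbers, which will be used until the end of section 5. Let $k\ge 4$ be an integer, let $a\ge 2$ be a power of
two, and define
$$m=a^k,\qquad q=m^{5k},\qquad N=m^{7k},\qquad L=k^2,\qquad r=32k^2,\qquad \ell=\log q.$$
We assume that
\begin{equation}\label{big}
a\ge (4\ell)^{Lr}. \tag{$*$}
\end{equation}
Since $\ell=5k^2\log a$, this holds whenever $a$ is large enough in terms of $k$. It implies that $a\ge \ell$ and $a\ge 2^{64k^4}$.

Let $Q=\{0,1\}^\ell$; thus $|Q|=q$. A {\em label} is a pair $(i,\beta)$, where $i\in [r]$ and $\beta$ is a map from $[L]\times [r]$ to
$[\ell]\cup\{\infty\}$. By \eqref{big}, the number of labels is $r(\ell+1)^{Lr}\le a$.

We will make two applications of the following, which is the usual random construction of a disperser (compare~\cite{sipser}).

\begin{thm}\label{disperse}
Let $A,B$ be nonempty finite sets, let $g,t$ be positive integers with $t\le |B|$, and let $\varepsilon>0$ satisfy
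$2|A|(2\varepsilon)^g<1$. Then there are maps $f_1,\ldots,f_t$ from $A$ to $B$ such that for every $X\subseteq A$ with $|X|\ge |B|$,
fewer than $g$ values of $i$ satisfy $|f_i(X)|<\varepsilon|B|$.
\end{thm}
\Proof
Let $b=|B|$, and choose all the values $f_i(x)$ independently and uniformly from $B$. If the conclusion fails, then there exist
$X\subseteq A$ with $|X|=b$, and $I\subseteq [t]$ with $|I|=g$, and sets $B_i\subseteq B$ with $|B_i|<\varepsilon b$, such that
$f_i(X)\subseteq B_i$ for each $i\in I$. There are at most $|A|^b2^t2^{bg}$ choices of these sets, and for each choice the
inclusions hold with probability at most $\varepsilon^{bg}$. So the probability of failure is at most
$\left(2|A|(2\varepsilon)^g\right)^b<1$. This proves \ref{disperse}.~\bbox

Next we construct $\Gamma$. It is a variant of a random lift~\cite{amit} of the complete graph on $[m]$, in which the matchings
join parts of a partition rather than single vertices, and different pairs of letters may use different partitions. Its triangles
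are removed by deletion, as in~\cite{erdos}.

\begin{thm}\label{gadget}
There exist a set $Z$ with $|Z|=N$, maps $\pi_1,\ldots,\pi_r$ from $Z$ to $Q$, and for all distinct $s,t\in [m]$ a label
$\lambda(s,t)=\lambda(t,s)$ and a permutation $\phi_{st}=\phi_{ts}^{-1}$ of $Q$, with the following properties.
\begin{itemize}
\item For every $X\subseteq Z$ with $|X|\ge q$, fewer than $r/4$ values of $i$ satisfy $|\pi_i(X)|<q/a$.
\item Let $P,P'\subseteq [m]$ be disjoint, each of size $a^4$, let $\sigma$ be a label, and for each $s\in P\cup P'$ let
$A_s\subseteq Q$ with $|A_s|\ge q/a$. Then there exist $s\in P$ and $t\in P'$ such that $\lambda(s,t)=\sigma$ and
$\phi_{st}(A_s)\cap A_t\ne\emptyset$.
\item Let $\Gamma$ be the graph on $[m]\times Z$ in which $(s,z)$ and $(t,z')$ are adjacent if $s\ne t$ and
$\phi_{st}(\pi_i(z))=\pi_i(z')$, where $i$ is the first term of $\lambda(s,t)$. Then $\Gamma$ has no triangle.
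\end{itemize}
\end{thm}
\Proof
Let $Z_0$ be a set of size $2N$. Since
$$4N(2/a)^{r/4}=4\cdot 2^{8k^2}a^{-k^2}<1,$$
it follows from \ref{disperse} that there are maps $\pi_1,\ldots,\pi_r$ from $Z_0$ to $Q$ satisfying the first bullet for all
$X\subseteq Z_0$. Fix such maps.

\bigskip
\noindent(1) {\em We can choose $\lambda$ so that for all $P,P',\sigma$ as in the second bullet, at least $a^7/2$ pairs
$(s,t)\in P\times P'$ satisfy $\lambda(s,t)=\sigma$.}

\bigskip
\noindent Give the unordered pairs of letters independent uniformly random labels. For fixed $P,P',\sigma$, the number of pairs
in question is binomial with mean at least $a^7$. By Chernoff's inequality it is less than $a^7/2$ with probability at most
$e^{-a^7/8}$. Since $\log m\le \ell\le a$, the number of choices of $P,P',\sigma$ is at most $am^{2a^4}\le 2^{3a^5}$, and
$2^{3a^5}e^{-a^7/8}<1$. This proves (1).

\bigskip
Fix $\lambda$ as in (1), and choose the permutations $\phi_{st}$ with $s<t$ independently and uniformly at random.

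\bigskip
\noindent(2) {\em The second bullet fails with probability less than $1/2$.}

\bigskip
\noindent Fix $P,P',\sigma$ and the sets $A_s$. For $s\in P$ and $t\in P'$, reveal the images under $\phi_{st}$ of the members of
$A_s$ one at a time. As long as none of them has landed in $A_t$, the next does so with probability at least $1/a$. Hence
$\phi_{st}(A_s)\cap A_t=\emptyset$ with probability at most $(1-1/a)^{q/a}\le e^{-q/a^2}$. These events are independent for
different pairs $(s,t)\in P\times P'$. So by (1), the probability that they hold for all pairs with label $\sigma$ is at most
$e^{-a^5q/2}$. The number of choices of $P,P',\sigma$ and the sets $A_s$ is at most $2^{3a^5}2^{2a^4q}\le 2^{5a^4q}$, and
$2^{5a^4q}e^{-a^5q/2}<1/2$. This proves (2).

\bigskip
Define $\Gamma_0$ on $[m]\times Z_0$ by the rule in the third bullet. Three vertices can form a triangle only if their letters are
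distinct. In that case they do so with probability $q^{-3}$, since the three pairs use independent permutations. Thus the expected
number of triangles in $\Gamma_0$ is at most
$$(2mN/q)^3=8m^{6k+3}\le N/2,$$
because $k\ge 4$. By Markov's inequality and (2), we can choose the permutations so that the second bullet holds and $\Gamma_0$ has
at most $N$ triangles. For each triangle, pick one of its vertices $(s,z)$ and delete $z$ from $Z_0$. At least $N$ members of $Z_0$
remain, and we let $Z$ consist of $N$ of them. This proves \ref{gadget}.~\bbox

\section{The construction}

Fix $Z$, the maps $\pi_i$, the labels $\lambda(s,t)$, the permutations $\phi_{st}$ and the graph $\Gamma$ as in \ref{gadget}.
Let $V=[m]^L$. First we choose the keys.

\begin{thm}\label{keys}
There are maps $h_1,\ldots,h_L$ from $V$ to $Z$ such that for every $Y\subseteq V$ with $|Y|\ge N$, fewer than $k$ values of $j$
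satisfy $|h_j(Y)|<aq$.
\end{thm}
\Proof
Let $\varepsilon=aq/N=am^{-2k}$. Then $2|V|(2\varepsilon)^k=2^{k+1}m^{1-k^2}<1$, and we may apply \ref{disperse} with $g=k$ and $t=L$.
This proves \ref{keys}.~\bbox

Fix such maps. For $x\in V$ and $c=(j,i)\in [L]\times [r]$, we write $x^c$ or $x^{j,i}$ for the binary string $\pi_i(h_j(x))$.
We define a graph $G$ with vertex set $V$ by specifying its nonadjacent pairs. Let $x,y\in V$ be distinct, let $j=\delta(x,y)$, and
let $\lambda(x_j,y_j)=(i,\beta)$. Then $x,y$ are {\em nonadjacent} in $G$ if and only if
\begin{itemize}
\item[(N1)] $\phi_{x_jy_j}(x^{j,i})=y^{j,i}$; and
\item[(N2)] $\delta(x^c,y^c)=\beta(c)$ for every $c\in [j-1]\times [r]$.
\end{itemize}
Both conditions are symmetric in $x$ and $y$. The first says that $(x_j,h_j(x))$ and $(y_j,h_j(y))$ are adjacent in $\Gamma$.

\begin{thm}\label{twins}
Let $v\in V$ be different from and nonadjacent to both of $x,y\in V$, and suppose that $j=\delta(v,y)<\delta(x,y)$. Let $i$ be the
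first term of $\lambda(v_j,y_j)$. Then $x^{j,i}=y^{j,i}$, and $\delta(v^c,x^c)=\delta(v^c,y^c)$ for every $c\in [j-1]\times [r]$.
\end{thm}
\Proof
We have $\delta(v,x)=j$ and $x_j=y_j$. So the pairs $v,x$ and $v,y$ satisfy (N1) with the same permutation, and (N2) with the same
label. This proves \ref{twins}.~\bbox

\begin{thm}\label{stratified}
$G$ is stratified.
\end{thm}
\Proof
If $\{x,y,z\}$ is a stable triple and all three values of $\delta$ equal $j$, then by (N1) the vertices
$(x_j,h_j(x))$, $(y_j,h_j(y))$, $(z_j,h_j(z))$ form a triangle of $\Gamma$, which is impossible. So (S1) holds.

For (S2), let $\{u,v,y\}$ and $\{x,v,y\}$ be stable triples, let $j'=\delta(u,y)$ and $j=\delta(v,y)$, and suppose that
$j'\le j<\delta(x,y)$. Let $\lambda(v_j,y_j)=(i,\beta)$ and $\lambda(u_{j'},y_{j'})=(i',\beta')$. From \ref{twins} we have:

\bigskip
\noindent(1) {\em $x^{j,i}=y^{j,i}$, and $\delta(v^c,x^c)=\delta(v^c,y^c)$ for every $c\in [j-1]\times [r]$.}

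\bigskip
\noindent We claim also:

\bigskip
\noindent(2) {\em $x^{j',i'}=y^{j',i'}$, and $\delta(u^c,y^c)\le \delta(v^c,y^c)$ for every $c\in [j'-1]\times [r]$.}

\bigskip
\noindent Suppose first that $j'=j$. Then $\delta(u,v)\ge j$, and by (S1) the inequality is strict. Hence $u_j=v_j$, and so
$(i',\beta')=(i,\beta)$. The first assertion now follows from (1), and the second holds because both sides equal $\beta(c)$, by (N2).

Now suppose that $j'<j$. Since $u$ is nonadjacent to both $v$ and $y$, and $\delta(u,y)<\delta(v,y)$, we can apply \ref{twins} with
$u,v$ in place of $v,x$. It tells us that $v^{j',i'}=y^{j',i'}$, and that $\delta(u^c,v^c)=\delta(u^c,y^c)$ for every
$c\in [j'-1]\times [r]$. From the first of these facts and (1), applied with $c=(j',i')$, we obtain
$x^{j',i'}=v^{j',i'}=y^{j',i'}$. From the second and the first statement of \ref{strings}, we obtain
$\delta(v^c,y^c)\ge \delta(u^c,y^c)$. This proves (2).

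\bigskip
Since $\delta(x,y)>j'$, we have $\delta(u,x)=j'$ and $x_{j'}=y_{j'}$. Thus the pairs $u,x$ and $u,y$ are governed by the same label
and the same permutation. The pair $u,y$ satisfies (N1), and so by (2) the pair $u,x$ does too. For each $c\in [j'-1]\times [r]$,
(1), (2) and the second statement of \ref{strings} give
$$\delta(u^c,x^c)=\delta(u^c,y^c)=\beta'(c),$$
and so $u,x$ satisfy (N2). Hence $u,x$ are nonadjacent. This proves \ref{stratified}.~\bbox

\section{Cliques}

In this section we bound $\omega(G)$. To find a nonadjacent pair between two sets of vertices we must first get control of (N2),
and the next lemma does this for one pair $c\in [L]\times[r]$ at a time. What matters is that the loss is a factor of $2\ell$ and
not of $2^\ell$.

\begin{thm}\label{constant}
Let $U,U'$ be disjoint nonempty finite sets, and let $f$ be a map from $U\cup U'$ to $Q$. Then there exist $W\subseteq U$ and
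$W'\subseteq U'$, with $|W|\ge |U|/(2\ell)$ and $|W'|\ge |U'|/(2\ell)$, such that $\delta(f(x),f(y))$ is the same for all $x\in W$
and $y\in W'$.
\end{thm}
\Proof
Let $\varepsilon=1/(2\ell)$; thus $\varepsilon\le 1/4$. For a binary string $p$, let $U_p$ be the set of $x\in U$ such that $f(x)$
begins with $p$, and let $\mu(p)=|U_p|/|U|$. Define $U'_p$ and $\mu'(p)$ similarly. Choose a string $p$, with length $d\le \ell$ as
large as possible, such that $\mu(p),\mu'(p)\ge 1-d\varepsilon$. (The empty string has this property.) Then $\mu(p),\mu'(p)\ge 1/2$.

If $d=\ell$ we take $U_p$ and $U'_p$. So we assume that $d<\ell$, and by exchanging $0$ and $1$ if necessary, that $\mu(p0)\ge 1/4$.
If $\mu'(p1)\ge \varepsilon$ we take $U_{p0}$ and $U'_{p1}$. Otherwise $\mu'(p0)\ge 1-(d+1)\varepsilon\ge 1/2$, and so
$\mu(p0)<1-(d+1)\varepsilon$ by the choice of $p$. Then $\mu(p1)>\varepsilon$, and we take $U_{p1}$ and $U'_{p0}$.
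This proves \ref{constant}.~\bbox

For the rest of this section, let $K$ be a clique of $G$. If $p$ is a string over $[m]$ of length at most $L$, let $K_p$ be the set
of members of $K$ that begin with $p$. If $p$ has length $j\ge 1$, we say $p$ is {\em rich} if $|h_j(K_p)|\ge aq$.

\begin{thm}\label{rich}
Let $1\le j\le L$, and let $p\in [m]^{j-1}$. There are fewer than $4a^5$ letters $s\in [m]$ such that $ps$ is rich.
\end{thm}
\Proof
Suppose not, and choose disjoint sets $R,R'$ of such letters, each of size $2a^5$. For each $s\in R\cup R'$ choose
$X_s\subseteq K_{ps}$ with $|X_s|=aq$, such that $h_j$ is injective on $X_s$. Let $U$ be the union of the sets $X_s$ with $s\in R$,
and define $U'$ similarly from $R'$. Thus $|U|=|U'|=2a^6q$.

Apply \ref{constant} to the maps $x\mapsto x^c$ for $c\in [j-1]\times [r]$ in turn, each time passing to the subsets it provides.
Since $(2\ell)^{-Lr}\ge 2/a$ by \eqref{big}, we obtain $W\subseteq U$ and $W'\subseteq U'$, each of size at least $4a^5q$, and a map
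$\beta$ from $[L]\times [r]$ to $[\ell]\cup\{\infty\}$, such that:

\bigskip
\noindent(1) {\em $\delta(x^c,y^c)=\beta(c)$ for all $x\in W$, $y\in W'$ and $c\in [j-1]\times [r]$.}

\bigskip
\noindent(The other values of $\beta$ are arbitrary.) For $s\in R\cup R'$ let $W_s=X_s\cap (W\cup W')$.

\bigskip
\noindent(2) {\em There exist $i\in [r]$, $P\subseteq R$ and $P'\subseteq R'$ with $|P|=|P'|=a^4$, such that
$|\pi_i(h_j(W_s))|\ge q/a$ for each $s\in P\cup P'$.}

\bigskip
\noindent Let $R_1$ be the set of $s\in R$ with $|W_s|\ge q$, and define $R_1'\subseteq R'$ similarly. Then
$$4a^5q\le |W|\le aq|R_1|+q|R|=aq|R_1|+2a^5q,$$
and so $|R_1|\ge 2a^4$; and similarly $|R_1'|\ge 2a^4$. Say $i\in [r]$ is {\em bad} for $s$ if $|\pi_i(h_j(W_s))|<q/a$.
If $s\in R_1\cup R_1'$ then $|h_j(W_s)|=|W_s|\ge q$, and so fewer than $r/4$ values of $i$ are bad for $s$, by the first bullet of
\ref{gadget}. Hence fewer than $r/2$ values of $i$ are bad for at least half the members of $R_1$, and the same holds for $R_1'$.
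So some $i$ is bad for less than half of $R_1$ and for less than half of $R_1'$. This proves (2).

\bigskip
Apply the second bullet of \ref{gadget} to $P,P'$, the label $(i,\beta)$, and the sets $A_s=\pi_i(h_j(W_s))$. We obtain $s\in P$,
$t\in P'$, $x\in W_s$ and $y\in W_t$ such that $\lambda(s,t)=(i,\beta)$ and $\phi_{st}(x^{j,i})=y^{j,i}$. Now $x$ begins with $ps$ and
$y$ begins with $pt$, so $\delta(x,y)=j$ and (N1) holds. By (1), (N2) holds too. Thus $x,y$ are nonadjacent, although both belong to
the clique $K$, a contradiction. This proves \ref{rich}.~\bbox

\begin{thm}\label{clique}
$|K|\le a^{14k^2}$.
\end{thm}
\Proof
Say a string $p$ is {\em heavy} if $|K_p|\ge N$. No string of length $L$ is heavy, and since $N=a^{7k^2}$, we may assume that the
empty string is heavy.

\bigskip
\noindent(1) {\em For $0\le d<L$, there are at most $8^La^{6k^2}$ heavy strings of length $d$.}

\bigskip
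\noindent Let $p$ be heavy, of length $d$, and let $J$ be the set of $j\in [d]$ such that $p_1\cdots p_j$ is not rich.
Since $K_p\subseteq K_{p_1\cdots p_j}$, every $j\in J$ satisfies $|h_j(K_p)|<aq$. So $|J|<k$, by \ref{keys}.
There are at most $2^L$ possibilities for $J$. Given $J$ and $p_1,\ldots,p_{j-1}$, there are at most $m$ possibilities for $p_j$ if
$j\in J$, and fewer than $4a^5$ if $j\notin J$, by \ref{rich}. Hence the number of possibilities for $p$ is at most
$2^Lm^k(4a^5)^L=8^La^{6k^2}$. This proves (1).

\bigskip
By considering its longest heavy prefix, we see that every member of $K$ belongs to some $K_{ps}$, where $p$ is heavy, $s\in [m]$,
and $ps$ is not heavy. Each such set has fewer than $N$ members. So by (1), and since $L8^L\le a$,
$$|K|\le L\cdot 8^La^{6k^2}\cdot mN\le a^{13k^2+k+1}\le a^{14k^2}.$$
This proves \ref{clique}.~\bbox

\section{Proof of the main theorem}

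Let us collect what we have shown.

\begin{thm}\label{summary}
Let $k\ge 4$ be an integer, and let $a\ge 2$ be a power of two such that $a\ge (20k^2\log a)^{32k^4}$. Then there is a graph $G$ in
which every induced tree is a near-caterpillar, with
$$|G|=a^{k^3},\qquad \alpha(G)\le 2^{k^2},\qquad \omega(G)\le a^{14k^2}.$$
\end{thm}
\Proof
The hypothesis is \eqref{big}. Let $G$ be the graph of section 4; it has $m^L=a^{k^3}$ vertices. By \ref{stratified} it is
stratified, with depth $k^2$, and the claims follow from \ref{trees}, \ref{stable} and \ref{clique}.
This proves \ref{summary}.~\bbox

This already disproves \ref{polyconj}, since these graphs satisfy
$$\chi(G)\ge |G|/\alpha(G)\ge a^{k^2(k-1)}\ge \omega(G)^{(k-1)/14},$$
and $k$ is arbitrary. Letting $k$ grow with $a$, we obtain the following, which contains all the results stated in the introduction.

\begin{thm}\label{mainthm2}
For all sufficiently large $w$, there is a graph $G$ in which every induced tree is a near-caterpillar, such that
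$\omega(G),\alpha(G)\le w$ and
$$\chi(G)\ge |G|/\alpha(G)\ge w^{(\log w)^{1/7}}.$$
\end{thm}
\Proof
Let $k=\lceil 30(\log w)^{1/7}\rceil$, and define $a$ by $\log a=\lfloor (\log w)/(14k^2)\rfloor$. As $w\to\infty$, we have
$\log a=\Theta(k^5)$, while
$$32k^4\log(20k^2\log a)=O(k^4\log k).$$
So for large $w$ the hypothesis of \ref{summary} holds; let $G$ be the graph it provides. Both $\omega(G)$ and $\alpha(G)$ are at
most $a^{14k^2}\le w$. Moreover, for large $w$ we have $\log a\ge (\log w)/(28k^2)$ and $k-1\ge 28(\log w)^{1/7}$, and hence
$$\log\left(|G|/\alpha(G)\right)\ge k^2(k-1)\log a\ge (k-1)(\log w)/28\ge (\log w)^{8/7}.$$
This proves \ref{mainthm2}.~\bbox

If a forest $H$ has a component that is not a near-caterpillar, then the graphs of \ref{mainthm2} are $H$-free, and so $H$ is not good.
Deleting the leaves of $S(2,2,2,2)$, $S(2,4,4)$ and $S(3,3,3)$ gives $K_{1,4}$, $S(1,3,3)$ and $S(2,2,2)$ respectively, so none of
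these three spiders is a near-caterpillar. This proves \ref{mainthm} and \ref{forests}. Finally, if $G$ is as in \ref{mainthm2} and
$n=|G|$, then $\log n\ge (\log w)^{8/7}$, and so $w\le 2^{(\log n)^{7/8}}$. This proves \ref{EH}.

\end{document}
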